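\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=27mm]{geometry}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\tri{\mathcal{T}}
\def\SU{\mathrm{SU}(2)}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{repbound}{Theorem~\ref{thm:bound}}
\newtheorem*{repknots}{Theorem~\ref{thm:knots}}
\newtheorem*{reptwist}{Theorem~\ref{thm:twist}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On the complexity of Dehn surgeries on knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dehn fillings whose complexity is known up to an additive constant have so far been found using cohomology classes with finite coefficients. We give a sharp lower bound on the size of a triangulation in terms of flat $\SU$--bundles, which also applies to integral homology spheres. As an application, it is shown that $1/k$--surgery on any non-trivial knot in the 3--sphere has complexity $|k|$ up to an additive constant, and that the same holds along every twist family of surgeries on the knot.
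\end{abstract}

\maketitle

\section{Introduction}

All Dehn surgeries on a knot can be triangulated by attaching layered solid tori to one fixed triangulation of its exterior. Up to an additive constant, the number of tetrahedra used is the sum of the partial quotients of the surgery slope. The problem is to decide whether these triangulations are close to minimal. For the unknot this leads to the conjecture of Matveev~\cite{Matveev} and of Jaco and Rubinstein~\cite{JR} on lens spaces. For other knots it was taken up by Cha~\cite{Cha-surgery} and by Jaco, Rubinstein, Spreer and Tillmann~\cite{JRST}. In this paper we solve it, up to an additive constant, for every twist family of surgeries on every non-trivial knot.

Manifolds are compact and oriented, and triangulations are allowed to be singular. The number of tetrahedra in a triangulation $\tri$ is written $|\tri|$. The \emph{complexity} $c(M)$ of a closed connected 3--manifold $M$ is the minimum of $|\tri|$ over its triangulations. If $\partial N$ is a torus and $\alpha,\beta$ is a basis of $H_1(\partial N;\Z)$, then the Dehn fillings $N(\alpha+k\beta)$, $k\in\Z$, form a \emph{twist family}. We first describe the lower bounds that were previously available.

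\subsection{Lower bounds via homology and geometry}

Jaco, Rubinstein and Tillmann~\cite{JRT-lens,JRT-norm} bound $c(M)$ from below by counting the Euler characteristic of normal surfaces dual to classes in $H^1(M;\Z_2)$. In this way they show that $c(L(2k,1))=2k-3$ for $k\ge2$. The method was applied to Dehn fillings in~\cite{JRST}, where the complexity is determined up to an additive constant for certain infinite families of \emph{even} fillings. Hobkirk and Spreer~\cite{HS} have recently used $\Z_3$--coefficients to treat the lens spaces $L(3k,1)$.

These arguments do not apply to the surgeries $S^3_{1/k}(K)$, which are integral homology spheres. Volume does not help either, since the simplicial volumes of all surgeries on $K$ are bounded. The other known approaches lose a multiplicative constant. Lackenby and Purcell~\cite{LP-fibred,LP-elliptic} determine the complexity of fibred hyperbolic manifolds of fixed fibre genus, and of elliptic and sol manifolds, up to a bounded factor. Cha~\cite{Cha-bounds} introduced the idea of bounding complexity by $\rho$--invariants. He proved that $c(M)\ge|\rho^{(2)}|/209139840$ for every Cheeger--Gromov invariant $\rho^{(2)}$ of $M$, and deduced that the complexity of integral surgeries on a knot grows linearly~\cite{Cha-surgery}. His constants were improved by Lim~\cite{Lim}.

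\subsection{Lower bounds via flat bundles}

We also use $\rho$--invariants, but we estimate a particular combination of them, for which the optimal constant can be found. Let $\rho(M,E)$ denote the Atiyah--Patodi--Singer invariant of a flat unitary bundle $E$. Its properties are collected in \S\ref{sec:rho}. Given flat $\SU$--bundles $A$ and $B$ over $M$, viewed as complex vector bundles of rank two, define
\begin{equation}\label{eq:D}
D(M;A,B)=\rho(M,A\otimes B)-2\rho(M,A)-2\rho(M,B).
\end{equation}
This vanishes if $A$ or $B$ is trivial. The following is proved in \S\ref{sec:bound}.

\begin{theorem}\label{thm:bound}
Let $\tri$ be a triangulation of a closed connected $3$--manifold $M$, and let $A,B,B'$ be flat $\SU$--bundles over $M$. Then
\[ |\tri|\ \ge\ \tfrac14\,\bigl|D(M;A,B)-D(M;A,B')\bigr|-2b_1(M)-1. \]
\end{theorem}

Equality is attained for $L(2k,1)$, $k\ge2$; see Remark~\ref{rem:sharp}. In the proof, the surface dual to a $\Z_2$--class is replaced by a 2--complex dual to $A$, and the bound again comes from a count of Euler characteristics.

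In \S\ref{sec:tori} we compute $D$ for Dehn fillings, up to a controlled error, from the holonomy on the boundary torus alone. The answer shows that a Dehn twist about a slope $\beta$ accounts for a whole tetrahedron if the holonomy along $\beta$ is close to $-1$. When $\beta$ is the longitude of a knot, such bundles must be irreducible. They are supplied by instanton gauge theory, through a theorem of Zentner~\cite{Zentner} that builds on work of Kronheimer and Mrowka~\cite{KM-surgery}.

For a rational number $p/q\neq0$, let $S(p/q)$ be the sum and $\ell(p/q)$ the number of the non-zero partial quotients of $|p/q|$, including the integer part. In \S\ref{sec:surgery} we obtain our main application.

\begin{theorem}\label{thm:knots}
There is an absolute constant $C_0$ with the following property. For every non-trivial knot $K\subset S^3$ there is a constant $C_K$ such that, for all rational $p/q\ne0$,
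\[ S(p/q)-C_0\,\ell(p/q)-C_K\ \le\ c\bigl(S^3_{p/q}(K)\bigr)\ \le\ S(p/q)+C_K. \]
\end{theorem}

\begin{corollary}\label{cor:spheres}
If $K\subset S^3$ is a non-trivial knot, then $c\bigl(S^3_{1/k}(K)\bigr)=|k|+O(1)$.
\end{corollary}

Non-triviality is necessary, since $1/k$--surgery on the unknot gives $S^3$. We know of no earlier infinite family of hyperbolic integral homology spheres whose complexity was determined up to an additive constant, or even asymptotically. We do not determine the additive constants. Also, because of the term $C_0\,\ell(p/q)$, the lower bound in Theorem~\ref{thm:knots} says nothing about slopes whose partial quotients are all small.

\subsection{Other classes of 3--manifolds}

For twist families the knot need not lie in the 3--sphere.

\begin{theorem}\label{thm:twist}
Let $N$ be a connected $3$--manifold whose boundary is a torus, and let $\alpha,\beta$ be a basis of $H_1(\partial N;\Z)$. Suppose that either
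\begin{enumerate}
\item the order of $\beta$ in $H_1(N;\Z)$ is infinite or even, or
\item $\beta$ is null-homologous in $N$ and $N(\beta)$ is irreducible.
\end{enumerate}
Then $c\bigl(N(\alpha+k\beta)\bigr)=|k|+O(1)$.
\end{theorem}

Zero-surgery on a non-trivial knot in $S^3$ is irreducible by a theorem of Gabai~\cite{Gabai}. So Theorem~\ref{thm:twist} covers every twist family of surgeries on such a knot.


\section{The $\rho$--invariant}\label{sec:rho}

\subsection{Definition and basic properties}

Let $M$ be a closed 3--manifold, possibly disconnected, and let $E$ be a flat unitary bundle of rank $r$ over $M$. Choose a Riemannian metric, and let $\eta(M,E)$ be the $\eta$--invariant of the odd signature operator with coefficients in $E$. By \cite[Theorem~2.4]{APS2},
\[ \rho(M,E)=\eta(M,E)-r\,\eta(M,\C) \]
does not depend on the metric. It is additive under disjoint unions and direct sums, vanishes on trivial bundles, and changes sign with the orientation. The operator is real in dimension three, so $\rho(M,\overline E)=\rho(M,E)$.

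We need one computation, for which see \cite[Proposition~2.12]{APS2} or \cite[Lemma~3.1]{CG}. View $L(a,1)$, $a\ge1$, as the circle bundle of Euler number $a$ over $S^2$. Let $L_\theta$ be the flat line bundle with holonomy $e^{2\pi i\theta}$ along the fibre, where $\theta\in\frac1a\Z$ and $0<\theta<1$. Then
\begin{equation}\label{eq:lens}
\rho(L(a,1),L_\theta)=\pm\bigl(2a\,\theta(1-\theta)-1\bigr),
\end{equation}
with a sign that depends only on conventions.

\begin{lemma}\label{lem:semi}
Suppose that $M$ is connected and that $\pi_1(M)$ is generated by $g$ elements. If $\varphi_n\to\varphi$ in $\Hom(\pi_1(M),\mathrm U(r))$, then
\[ \limsup_{n\to\infty}\,|\rho(M,\varphi_n)-\rho(M,\varphi)|\le r(g+1). \]
In particular, on a fixed closed $3$--manifold the $\rho$--invariants of all flat unitary bundles of a fixed rank are bounded.
\end{lemma}

\begin{proof}
For large $n$, the representations are the holonomies of a smoothly convergent sequence of flat connections on a single bundle. The $\eta$--invariant varies continuously, except for the contribution of the signs of those eigenvalues that tend to zero \cite[\S2]{APS3}. Their number is the dimension of the kernel of the limiting operator, which is $\dim H^0(M;\varphi)+\dim H^1(M;\varphi)\le r+rg$. Hence $\rho$ is locally bounded on the compact space of representations, and so it is bounded.
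\end{proof}

\subsection{Cutting and pasting}

Let $X_1,X_2,X_3$ be 3--manifolds with the same oriented boundary $\Sigma$. Suppose they carry flat unitary bundles of rank $r$ whose restrictions to $\Sigma$ are identified with one bundle $E$. Write $\rho_{ij}$ for the $\rho$--invariant of the resulting bundle over $X_i\cup_\Sigma-X_j$.

\begin{proposition}\label{pro:paste}
In this situation,
\[ |\rho_{12}+\rho_{23}-\rho_{13}|\ \le\ \tfrac12\dim H_1(\Sigma;E)+\tfrac r2\dim H_1(\Sigma;\C). \]
If $X_1=X_2$, so that only their bundles differ, then the second term on the right can be omitted.
\end{proposition}

\begin{proof}
Let $\mathcal L_i^E\subset H_1(\Sigma;E)$ and $\mathcal L_i\subset H_1(\Sigma;\C)$ be the Lagrangian subspaces of classes that die in $X_i$. The cut-and-paste formula of Toffoli \cite[\S3]{Toffoli} (see also \cite[\S8]{KL}) states that
\[ \rho_{12}+\rho_{23}-\rho_{13}=\pm\bigl(\tau(\mathcal L_1^E,\mathcal L_2^E,\mathcal L_3^E)-r\,\tau(\mathcal L_1,\mathcal L_2,\mathcal L_3)\bigr), \]
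where $\tau$ is the Maslov triple index. No connectedness is needed here: one glues $(X_1\cup-X_2)\times I$ to $(X_2\cup-X_3)\times I$ along $X_2$, computes the twisted and untwisted signatures by Wall's theorem~\cite{Wall}, and applies \cite[Theorem~2.4]{APS2}. The triple index is the signature of a form on a subquotient of any one of the three Lagrangians, and it vanishes if two of them coincide.
\end{proof}

A flat unitary bundle over a closed connected surface has no homology in degrees $0$ and $2$ if the holonomy along some loop has no non-zero fixed vector. Over a torus such a bundle is therefore \emph{acyclic}, meaning that all of its homology vanishes.

\begin{lemma}\label{lem:reglue}
Let $E$ and $E'$ be flat unitary bundles over a closed $3$--manifold $G$. Suppose that they become isomorphic after $G$ is cut along disjoint tori over which $E$ is acyclic. Then $\rho(G,E)=\rho(G,E')$.
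\end{lemma}

\begin{proof}
Let $X_1=X_2$ be a product neighbourhood of the tori, carrying $E$ and $E'$ respectively, and let $-X_3$ be the closure of its complement. By Proposition~\ref{pro:paste}, $\rho(G,E)-\rho(G,E')=\rho_{12}$. This is the invariant of a bundle over a union of 3--tori. A flat unitary bundle over $\R^3/\Z^3$ is a sum of line bundles. The map $x\mapsto-x$ reverses orientation and takes each flat line bundle to its conjugate, so $\rho_{12}=0$.
\end{proof}


\section{Flat bundles and triangulations}\label{sec:bound}

We now prove the lower bound stated in the introduction. The proof doubles a submanifold twice. Each doubling changes the quantity we wish to estimate by at most the rank of a homology group of a surface, and the two ranks add up to a count of faces. What remains is the $\rho$--invariant of a graph manifold, and this vanishes by symmetry. The decomposition of the first double is the one familiar from the theory of shadows~\cite{CT}.

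\begin{repbound}
Let $\tri$ be a triangulation of a closed connected $3$--manifold $M$, and let $A,B,B'$ be flat $\SU$--bundles over $M$. Then
\[ |\tri|\ \ge\ \tfrac14\,\bigl|D(M;A,B)-D(M;A,B')\bigr|-2b_1(M)-1. \]
\end{repbound}

\begin{proof}
Choose a spanning tree in the dual graph of $\tri$. It misses $|\tri|+1$ of the faces. Choose flat $\SU$--trivialisations of $A$ over the open tetrahedra that agree across the faces met by the tree. At each face $f$ the two trivialisations differ by an element $h_f\in\SU$, defined up to inversion. Let $Q$ be the subcomplex formed by the faces with $h_f\ne1$, together with their edges and vertices. Write $n_i$ for the number of $i$--cells of $Q$. Then
\begin{equation}\label{eq:faces}
n_2\le|\tri|+1.
\end{equation}
For each face $f$ of $Q$, the matrix $h_f$ has no non-zero fixed vector, because it lies in $\SU$ and is not the identity.

The set $M\setminus Q$ is connected. The chosen trivialisations fit together across the faces not in $Q$. They also extend over the edges and vertices not in $Q$, since the 1--skeleton does not separate $M$ locally. So $A$ is trivialised over $M\setminus Q$. If $Q$ is empty, there is nothing to prove.

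Let $U$ be a regular neighbourhood of $Q$, with one $i$--handle for each $i$--cell, and let $Y=U\cup-U$ be its double. Let $A_Y$ be the bundle over $Y$ that equals $A$ on the first half and is trivial on the second, the two being glued by the trivialisation of $A$ over $\partial U$. Let $B_Y$ and $B'_Y$ be the pull-backs of $B$ and $B'$ under the folding map $Y\to U$.

\medskip
\noindent{\bf Claim 1}: We have
\[ \bigl|\rho(M,A\otimes B)-2\rho(M,B)-\rho(Y,A_Y\otimes B_Y)\bigr|\le4\bigl(n_1-n_2+b_1(M)\bigr), \]
and the same holds for $B'$.

\medskip
\noindent{\bf Proof of Claim 1}: Apply Proposition~\ref{pro:paste} with $X_1=X_2=U$, carrying $A\otimes B$ and $\C^2\otimes B$ respectively, and with $-X_3$ the closure of $M\setminus U$. Then
\[ \rho_{12}=\rho(Y,A_Y\otimes B_Y),\qquad\rho_{23}=2\rho(M,B),\qquad\rho_{13}=\rho(M,A\otimes B). \]
Let $g$ be the sum of the genera of the components of $\partial U$. The first homology of $\partial U$ with coefficients in a bundle of rank four has dimension at most $8g$, so the error is at most $4g$. Since $M\setminus U$ is connected, the Mayer--Vietoris sequence gives $b_0(\partial U)\le b_0(U)+b_1(M)\le n_0+b_1(M)$. Hence
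\[ g=b_0(\partial U)-\chi(Q)\le n_1-n_2+b_1(M). \]
This proves the claim.\qed

\medskip
Write $Y=Y_0\cup Y_1$, where $Y_0$ is the preimage of the 0--handles of $U$ and $Y_1$ is the preimage of the other handles. We describe $Y_1$ explicitly.

The 2--handle of a face $f$ is $H_f\times[-1,1]$, where $H_f$ is a hexagon with three \emph{long} sides on 1--handles and three \emph{short} sides on 0--handles. It meets $\partial U$ in $H_f\times\{\pm1\}$, so its preimage is $H_f\times S^1$. We call the circles $\{x\}\times S^1$ \emph{fibres}. A fibre crosses $f$ once in the first half of $Y$ and returns through the second half. So the holonomy of $A_Y$ along it is conjugate to $h_f^{\pm1}$.

The 1--handle of an edge $e$ is the product of an interval $I$ and a disc. It meets the 2--handles in $d_e\ge1$ strips, where $d_e$ is the number of sides of faces of $Q$ that are identified with $e$. Its preimage is $I\times S_e$, where $S_e$ is a sphere with $d_e$ holes whose boundary circles are fibres.

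The manifold $Y_1$ is the union of these pieces along annuli. Since $\sum_e d_e=3n_2$, we have
\begin{equation}\label{eq:chi}
\chi(Y_1)=\sum_e(2-d_e)=2n_1-3n_2.
\end{equation}
The surface $\partial Y_1$ is made up of the surfaces $\partial I\times S_e$ and the annuli over the short sides. In particular, each of its components contains a fibre.

The bundles $B_Y$ and $B'_Y$ are trivial over the preimage of each handle. Fix $\SU$--trivialisations of both over $Y_0$. Let $G=Y_1\cup-Y_1$ be the double of $Y_1$, and let $A_G$ be the pull-back of $A_Y$ under the folding map $G\to Y_1$. Let $B_G$ be the flat $\SU$--bundle that equals $B_Y$ on the first half of $G$ and $B'_Y$ on the second, glued by the fixed trivialisations.

\medskip
\noindent{\bf Claim 2}: We have
\[ \bigl|\rho(Y,A_Y\otimes B_Y)-\rho(Y,A_Y\otimes B'_Y)-\rho(G,A_G\otimes B_G)\bigr|\le4(3n_2-2n_1). \]

\noindent{\bf Proof of Claim 2}: Apply Proposition~\ref{pro:paste} with $X_1=X_2=Y_1$, carrying $A_Y\otimes B_Y$ and $A_Y\otimes B'_Y$ respectively, and with $X_3=-Y_0$. The bundle over $\partial Y_1$ is $A_Y\otimes\C^2$. Its holonomy along a fibre has no non-zero fixed vector, so it has homology only in degree one. By \eqref{eq:chi}, the dimension of this homology is $-4\chi(\partial Y_1)=-8\chi(Y_1)=8(3n_2-2n_1)$.\qed

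\medskip
\noindent{\bf Claim 3}: We have $\rho(G,A_G\otimes B_G)=0$.

\medskip
\noindent{\bf Proof of Claim 3}: Doubling the pieces of $Y_1$ decomposes $G$ along tori into pieces $S^1\times S_e$ and $P_f\times S^1$. Here $P_f$ is the pair of pants obtained by doubling $H_f$ along its short sides. Each of the tori contains a fibre, along which $B_G$ has trivial holonomy and $A_G$ has holonomy conjugate to some $h_f^{\pm1}\neq1$. So $A_G\otimes B_G$ is acyclic over these tori.

Let $\sigma$ be the involution of $G$ that exchanges its halves. It reverses orientation, preserves each piece, and satisfies $\sigma^*A_G\cong A_G$. We show that $\sigma^*B_G\cong B_G$ over each piece.

Over $S^1\times S_e$, the bundle $B_G$ is pulled back from the circle, which $\sigma$ reflects. Every element of $\SU$ is conjugate to its inverse, so the two bundles are isomorphic. Over $P_f\times S^1$, the bundle $B_G$ is pulled back from $P_f$, and $\sigma$ maps each boundary curve of $P_f$ to itself with the opposite orientation. A representation of the free group $\langle x,y\rangle$ in $\SU$ is determined up to conjugacy by the traces of $x$, $y$ and $xy$. So a flat $\SU$--bundle over $P_f$ is determined by the traces along the three boundary curves. As $\tr h=\tr h^{-1}$ in $\SU$, the two bundles are again isomorphic.

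Lemma~\ref{lem:reglue} now gives
\[ \rho(G,A_G\otimes B_G)=\rho\bigl(G,\sigma^*(A_G\otimes B_G)\bigr)=-\rho(G,A_G\otimes B_G), \]
which proves the claim.\qed

\medskip
The term $2\rho(M,A)$ cancels in $D(M;A,B)-D(M;A,B')$. The three claims therefore give
\[ |D(M;A,B)-D(M;A,B')|\le8\bigl(n_1-n_2+b_1(M)\bigr)+4(3n_2-2n_1)=4n_2+8b_1(M), \]
and the theorem follows from \eqref{eq:faces}.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $M=L(2k,1)$ with $k\ge2$, let $A=B=L_{1/2}\oplus L_{1/2}$, and let $B'$ be trivial. Then $A\otimes B$ is trivial, and \eqref{eq:lens} gives $|D(M;A,B)|=8(k-1)$. So Theorem~\ref{thm:bound} yields $|\tri|\ge2k-3$. This is the complexity found in~\cite{JRT-lens}, and hence the constant $\frac14$ cannot be improved.
\end{remark}


\section{Manifolds with torus boundary}\label{sec:tori}

We extend $D$ to manifolds bounded by tori, in such a way that it is additive up to a bounded error. In this section $x\approx y$ means that $|x-y|$ is bounded by an absolute constant. For $s\in\R/\Z$, let $\|s\|\in[0,\frac12]$ be the distance from $s$ to $0$.

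\subsection{Closures}

Let $T=\R^2/\Z^2$, and let $e_1,e_2$ be the standard basis of $H_1(T;\Z)$. Write $L(x,y)$ for the flat line bundle over $T$ with holonomies $e^{2\pi ix}$ and $e^{2\pi iy}$ along $e_1$ and $e_2$. Every flat $\SU$--bundle over $T$ has the form $L(x,y)\oplus L(-x,-y)$.

A 3--manifold is \emph{marked} if each of its boundary components is identified with $T$, with either orientation. We describe a marking by the corresponding basis of homology. The basic example is $\Pi=P\times S^1$, where $P$ is a pair of pants. Let $h$ be the class of the circle factor, and orient the boundary curves of $P$ so that $\partial_0=\partial_1+\partial_2$ in homology. Mark the $i$--th boundary torus by $(\partial_i,h)$, and orient $\Pi$ so that $\partial\Pi=T\sqcup-T\sqcup-T$.

\begin{lemma}\label{lem:cap}
There is a connected $3$--manifold $Z$ with $\partial Z=T\sqcup-T\sqcup-T$ and the following property. For all flat $\SU$--bundles $A$ and $B$ over $T$, the bundles $A\otimes B$, $A\oplus A$ and $B\oplus B$ over the three boundary tori extend to a flat unitary bundle over $Z$.
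\end{lemma}

\begin{proof}
The manifold $\Pi$ carries a flat line bundle that makes it a cobordism from $L(x+x',y)$ to $L(x,y)\sqcup L(x',y)$. Exchanging the two coordinates gives a similar cobordism for the second variable. Composing three such cobordisms gives a fixed manifold $Z_0$ which, for all values of the parameters, is a cobordism
\[ \text{from}\quad L(x+x',y+y')\quad\text{to}\quad L(x,y)\sqcup L(x',y')\sqcup L(x,y')\sqcup L(x',y). \]
Let $A=L(x,y)\oplus L(-x,-y)$ and $B=L(x',y')\oplus L(-x',-y')$. Take the direct sum of the four line bundles over $Z_0$ with parameters $\pm(x,y)$ and $\pm(x',y')$. It restricts to $A\otimes B$, $A\oplus A$ and $B\oplus B$ over the first three boundary tori. Over the other two it restricts to $\bigoplus L(\pm x,\pm y')$ and $\bigoplus L(\pm x',\pm y)$, where the signs are independent.

Cap each of these two tori with the orientable twisted $I$--bundle over the Klein bottle. Its fundamental group is $\langle a,b\mid aba^{-1}=b^{-1}\rangle$, and we mark its boundary by $(a^2,b)$. Every bundle of the form $L(s,t)\oplus L(s,-t)$ extends over it, by
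\[ a\mapsto e^{\pi is}\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
b\mapsto\begin{pmatrix}e^{2\pi it}&0\\0&e^{-2\pi it}\end{pmatrix}. \]
Both bundles to be extended are sums of two bundles of this form.
\end{proof}

Let $X$ be a marked manifold with flat $\SU$--bundles $A$ and $B$. Equip $X^\sharp=X\sqcup-X\sqcup-X$ with the bundle that equals $A\otimes B$, $A\oplus A$ and $B\oplus B$ on the three copies. Attaching a suitably oriented copy of $Z$ for each component of $\partial X$ gives a closed manifold $\widehat X$, which depends only on the marked manifold $X$. A \emph{closure} of $(X;A,B)$ is a flat unitary bundle over $\widehat X$ whose restriction to $X^\sharp$ is isomorphic to the given one. Closures exist by Lemma~\ref{lem:cap}. We choose one and define $D(X;A,B)$ to be its $\rho$--invariant. For closed $X$ this agrees with \eqref{eq:D}.

\begin{lemma}\label{lem:additive}
The following hold for marked manifolds with at most three boundary components.
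\begin{enumerate}
\item Changing the closure changes $D(X;A,B)$ by at most an absolute constant. In particular, $D(-X;A,B)\approx-D(X;A,B)$.
\item For fixed $X$, the number $|D(X;A,B)|$ is bounded independently of $A$ and $B$.
\item If $X$ is obtained by gluing $X'$ to $X''$ along one torus using the markings, then
\[ D(X;A,B)\approx D(X';A,B)+D(X'';A,B). \]
\end{enumerate}
\end{lemma}

\begin{proof}
We use Proposition~\ref{pro:paste} for bundles of rank four and surfaces consisting of at most nine tori, so its error term is bounded by an absolute constant.

For (1), take $X_1=X^\sharp$, and let $-X_2=-X_3$ be the union of the attached copies of $Z$, carrying the two closures. Then $\rho_{23}$ is the invariant of a bundle over at most three copies of the double of $Z$. It is bounded by Lemma~\ref{lem:semi}.

Part (2) is Lemma~\ref{lem:semi} applied to $\widehat X$.

For (3), take a closure of $X$. The three copies of the gluing torus split $\widehat X$ as $X_1\cup-X_3$, where $X_1$ contains $X'^\sharp$ and $-X_3$ contains $X''^\sharp$. Let $X_2=\pm Z$ carry a bundle given by Lemma~\ref{lem:cap}. Then $\rho_{12}$, $\rho_{23}$ and $\rho_{13}$ are the invariants of closures of $X'$, $X''$ and $X$.
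\end{proof}

\subsection{Solid tori}

For $a\ge0$, let $V_a$ be the marked solid torus with oriented boundary $T$ and meridian $e_1+ae_2$. Its fundamental group is generated by $e_2$. For $s\in\R/\Z$, let $A_s$ be the flat $\SU$--bundle whose holonomy along $e_2$ has eigenvalues $e^{\pm2\pi is}$.

\begin{lemma}\label{lem:solid}
There is a sign $\varepsilon_0$ such that, for all $a\ge1$ and all $s,t\in\R/\Z$,
\[ D(V_a;A_s,A_t)\approx8\varepsilon_0\,a\min\{\|s\|,\|t\|\}. \]
\end{lemma}

\begin{proof}
Write $F(a)=D(V_a;A_s,A_t)$. Attaching $V_a$ and $V_b$ to the last two boundary tori of $\Pi$ gives $V_{a+b}$. By Lemma~\ref{lem:additive}, $|F(a+b)-F(a)-F(b)|\le\kappa_0$ for an absolute constant $\kappa_0$. By induction,
\begin{equation}\label{eq:homog}
|F(a)-F(na)/n|\le\kappa_0\qquad\text{for all }n\ge1.
\end{equation}

First suppose that $s$ and $t$ are rational, and let $n$ be a common multiple of their denominators. Over $V_{na}$ both bundles have trivial holonomy along $e_1$. So they extend over $V_{na}\cup-V_0$, which is the lens space $L(na,1)$ with fibre $e_2$. Let $\omega$ be the function of period one with $\omega(\theta)=\theta(1-\theta)$ on $[0,1]$. Lemma~\ref{lem:additive} and \eqref{eq:lens} give
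\[ F(na)\approx4\varepsilon_0\,na\,\bigl(2\omega(s)+2\omega(t)-\omega(s+t)-\omega(s-t)\bigr), \]
where $\varepsilon_0$ depends only on conventions. The bracket is symmetric in $s$ and $t$ and even in each of them, and it equals $2t$ if $0\le t\le s\le\frac12$. So it equals $2\min\{\|s\|,\|t\|\}$. Letting $n\to\infty$ in \eqref{eq:homog} proves the lemma in this case.

In general, fix $a$ and choose rational points $(s_n,t_n)\to(s,t)$. After passing to a subsequence, the holonomy representations of the corresponding closures converge in $\Hom(\pi_1(\widehat V_a),\mathrm U(4))$. The limit has the required eigenvalues on the cores of the three solid tori, so it is a closure of $(V_a;A_s,A_t)$. The group $\pi_1(\widehat V_a)$ is a quotient of $\pi_1(Z)$. Hence the bound in Lemma~\ref{lem:semi} does not depend on $a$, and the result follows from the rational case and Lemma~\ref{lem:additive}(1).
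\end{proof}

\subsection{Dehn fillings}\label{sec:fillings}

Let $N$ be a connected 3--manifold whose boundary is a torus, and fix a basis $v_0,v_1$ of $H_1(\partial N;\Z)$. Given positive integers $a_1,\dots,a_m$, define
\begin{equation}\label{eq:slopes}
v_{j+1}=v_{j-1}+a_jv_j\qquad(1\le j\le m).
\end{equation}
The restriction of a flat $\SU$--bundle $A$ to $\partial N$ determines a homomorphism $u_A\colon H_1(\partial N;\Z)\to\R/\Z$, up to sign, such that the holonomy along $v$ has eigenvalues $e^{\pm2\pi iu_A(v)}$.

\begin{proposition}\label{pro:filling}
There are an absolute constant $\kappa$, and a sign $\varepsilon$ and a constant $C$ depending only on $(N,v_0,v_1)$, such that for all flat $\SU$--bundles $A$ and $B$ over $M=N(v_{m+1})$,
\[ \Bigl|D(M;A,B)-8\varepsilon\sum_{j=1}^m(-1)^ja_j\min\bigl\{\|u_A(v_j)\|,\|u_B(v_j)\|\bigr\}\Bigr|\le\kappa m+C. \]
\end{proposition}

\begin{proof}
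Cut the filling solid torus along tori parallel to its boundary, so that
\[ M=N\cup W_1\cup\dots\cup W_m\cup V. \]
Here $W_j$ is a thickened torus, marked by $(v_{j-1},v_j)$ on the side of $N$ and by $(v_j,v_{j+1})$ on the other side. The solid torus $V$ has the second vector of its marking as meridian, so up to orientation it is a fixed marked manifold.

Attach $V_{a_j}$ to $\Pi$ along the torus marked $(\partial_1,h)$. The result is a thickened torus in which $\partial_2=\partial_0+a_jh$. If we mark its second boundary component by $(h,\partial_2)$ instead of $(\partial_2,h)$, we obtain $W_j$ up to orientation, with $\partial_0=v_{j-1}$ and $h=v_j$. The bases $(v_{j-1},v_j)$ and $(v_j,v_{j+1})$ are oppositely oriented, so the orientation alternates with $j$. Lemmata~\ref{lem:additive} and~\ref{lem:solid} give
\[ D(W_j;A,B)\approx8\varepsilon(-1)^ja_j\min\bigl\{\|u_A(v_j)\|,\|u_B(v_j)\|\bigr\}. \]
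Now apply Lemma~\ref{lem:additive}(3) to each of the $m+1$ tori, and bound the contributions of $N$ and $V$ by Lemma~\ref{lem:additive}(2).
\end{proof}


\section{The complexity of Dehn surgeries}\label{sec:surgery}

It remains to find bundles for which the sum in Proposition~\ref{pro:filling} is large. We keep the notation of \S\ref{sec:fillings}, and begin with the well known upper bound.

\subsection{Layered triangulations}

\begin{lemma}\label{lem:upper}
There is a constant $C$ depending only on $(N,v_0,v_1)$ such that
\[ c(N(v_{m+1}))\le a_1+\dots+a_m+C. \]
\end{lemma}

\begin{proof}
Fix a triangulation of $N$ with two boundary triangles and boundary edges $v_0$, $v_1$ and $v_0+v_1$. Also fix a triangulated solid torus with two boundary triangles in which one boundary edge is a meridian; see~\cite{JR}. Layering a tetrahedron on a boundary edge replaces that edge by the other diagonal. We can thus produce the edges $v_{j-1}+iv_j$, for $j=1,\dots,m$ and $i=1,\dots,a_j$, in this order and at a cost of at most one tetrahedron each. The last of them is $v_{m+1}$. Attach the solid torus with its meridional edge on this edge.
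\end{proof}

\subsection{Knots in the 3--sphere}

Let $\Lambda(N)\subset\Hom(H_1(\partial N;\Z),\R/\Z)$ be the set of all $\pm u_A$, where $A$ ranges over the flat $\SU$--bundles over $N$. It contains the restriction of every homomorphism $H_1(N;\Z)\to\R/\Z$. If $u\in\Lambda(N)$ vanishes on a slope $v$, then the corresponding bundle extends over $N(v)$.

\begin{theorem}[Zentner {\cite[Theorem~7.1]{Zentner}}]\label{thm:Zentner}
Let $N$ be the exterior of a non-trivial knot in $S^3$, with meridian $\mu$ and longitude $\lambda$. In the coordinates $(u(\mu),u(\lambda))$, the intersection of $\Lambda(N)$ with the cylinder $[0,\frac12]\times\R/\Z$ contains an embedded closed curve that is homologically non-trivial in the cylinder.
\end{theorem}

\begin{repknots}
There is an absolute constant $C_0$ with the following property. For every non-trivial knot $K\subset S^3$ there is a constant $C_K$ such that, for all rational $p/q\ne0$,
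\[ S(p/q)-C_0\,\ell(p/q)-C_K\ \le\ c\bigl(S^3_{p/q}(K)\bigr)\ \le\ S(p/q)+C_K. \]
\end{repknots}

\begin{proof}
Passing to the mirror image of $K$ if necessary, we may assume that $p$ and $q$ are positive and coprime. Let $N$ be the exterior of $K$, let $M=S^3_{p/q}(K)$, and let $a_1,\dots,a_m$ be the non-zero partial quotients of $p/q$. Put $(v_0,v_1)=(\lambda,\mu)$ if $p\ge q$, and $(v_0,v_1)=(\mu,\lambda)$ if $p<q$. In both cases \eqref{eq:slopes} gives $v_{m+1}=p\mu+q\lambda$. So the upper bound is Lemma~\ref{lem:upper}.

\medskip
\noindent{\bf Claim}: For all $z_1,\dots,z_m\in\{0,\frac12\}$, there is a flat $\SU$--bundle $A$ over $M$ with $\|u_A(v_j)-z_j\|\le2/a_j$ for $1\le j\le m$.

\medskip
\noindent{\bf Proof of Claim}: For $t\in\R$, define $u_t(v)=t\,(v\cdot v_{m+1})\in\R/\Z$, using the intersection pairing on $\partial N$. This homomorphism vanishes on $v_{m+1}$. Put $w_j=|v_j\cdot v_{m+1}|$, so that $u_t(v_j)=\pm w_jt$. The intersection numbers alternate in sign, and
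\[ w_{m+1}=0,\qquad w_m=1,\qquad w_{j-1}=a_jw_j+w_{j+1}. \]
In particular, $w_{j-1}\ge a_jw_j$ and $w_{j-1}\ge2w_{j+1}$.

Let $t_m=z_m$. For $j=m-1,\dots,1$ in turn, choose $t_j$ with $w_jt_j\equiv z_j\pmod1$ and $|t_j-t_{j+1}|\le1/(2w_j)$. We now find $t_0$ with $|t_0-t_1|\le1/(2w_0)$ and $u_{t_0}\in\Lambda(N)$.

If $v_0=\lambda$, let $t_0$ be a point of $\frac1{w_0}\Z$ nearest to $t_1$. Then $u_{t_0}(\lambda)=0$, so $u_{t_0}$ extends to $H_1(N;\Z)$.

If $v_0=\mu$, choose an integer $i$ such that $t_1$ lies in $J=[\frac i{2w_0},\frac{i+1}{2w_0}]$. As $t$ runs through $J$, either $u_t$ or $-u_t$ traces a straight arc that joins the two boundary circles of $[0,\frac12]\times\R/\Z$. The complement of this arc in the cylinder is simply connected. So the arc meets the curve given by Theorem~\ref{thm:Zentner}, and we let $t_0\in J$ correspond to a point of intersection.

In both cases, for $1\le j\le m$ we have
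\[ |t_0-t_j|\le\sum_{i=0}^{j-1}\frac1{2w_i}\le\frac1{2w_{j-1}}\Bigl(1+1+\tfrac12+\tfrac12+\tfrac14+\tfrac14+\cdots\Bigr)=\frac2{w_{j-1}}. \]
Hence $\|w_jt_0-z_j\|\le2w_j/w_{j-1}\le2/a_j$. Since $z_j=-z_j$ in $\R/\Z$, a bundle with $u_A=u_{t_0}$ has the required property.\qed

\medskip
Apply the claim three times. For $A$, take $z_j=\frac12$ for all $j$. For $B$, take $z_j=\frac12$ exactly when $j$ is even. For $B'$, take $z_j=\frac12$ exactly when $j$ is odd. Proposition~\ref{pro:filling} then gives
\begin{align*}
\Bigl|D(M;A,B)-4\varepsilon\sum_{j\text{ even}}a_j\Bigr|&\le(16+\kappa)m+C,\\
\Bigl|D(M;A,B')+4\varepsilon\sum_{j\text{ odd}}a_j\Bigr|&\le(16+\kappa)m+C.
\end{align*}
As $b_1(M)=0$, Theorem~\ref{thm:bound} yields
\[ c(M)\ge a_1+\dots+a_m-\bigl(8+\tfrac\kappa2\bigr)m-\tfrac C2-1. \]
Only two bases $(v_0,v_1)$ occur for each of $K$ and its mirror image, so $C$ can be taken to depend only on $K$.
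\end{proof}

Corollary~\ref{cor:spheres} is the case $p/q=1/k$, in which $S(p/q)=|k|$ and $\ell(p/q)=1$.

\subsection{Twist families}

For knots in other manifolds we use the following extension of Theorem~\ref{thm:Zentner}. It combines a result of Ghosh, Sivek and Zentner \cite[Proposition~3.1]{GSZ} with the non-vanishing theorem for instanton homology of Kronheimer and Mrowka \cite[Theorem~7.21]{KM-sutures}, in the form stated in \cite[Theorem~2.2]{GSZ}.

\begin{theorem}\label{thm:GSZ}
Let $N$ be the exterior of a null-homologous knot in a closed $3$--manifold, with meridian $\alpha$ and longitude $\beta$, and suppose that $N(\beta)$ is irreducible. Use the coordinates $(u(\alpha),u(\beta))$. Then the image of $\Lambda(N)$ in the sphere $(\R/\Z)^2/\pm1$ contains either one of the points $(0,\frac12)$ and $(\frac12,\frac12)$, or an embedded closed curve that separates these two points.
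\end{theorem}

\begin{reptwist}
Let $N$ be a connected $3$--manifold whose boundary is a torus, and let $\alpha,\beta$ be a basis of $H_1(\partial N;\Z)$. Suppose that either
\begin{enumerate}
\item the order of $\beta$ in $H_1(N;\Z)$ is infinite or even, or
\item $\beta$ is null-homologous in $N$ and $N(\beta)$ is irreducible.
\end{enumerate}
Then $c\bigl(N(\alpha+k\beta)\bigr)=|k|+O(1)$.
\end{reptwist}

\begin{proof}
Since $\beta$ can be replaced by $-\beta$, we may assume that $k$ is large and positive. Put $M_k=N(\alpha+k\beta)$, and take $(v_0,v_1)=(\alpha,\beta)$, $m=1$ and $a_1=k$. Lemma~\ref{lem:upper} gives the upper bound. For the lower bound it suffices to find $u\in\Lambda(N)$ with
\begin{equation}\label{eq:goal}
u(\alpha+k\beta)=0\qquad\text{and}\qquad\|u(\beta)-\tfrac12\|=O(1/k).
\end{equation}
Indeed, the corresponding bundle $A$ then satisfies $|D(M_k;A,A)|=4k+O(1)$ by Proposition~\ref{pro:filling}. As $b_1(M_k)\le b_1(N)$, Theorem~\ref{thm:bound} with $B=A$ and $B'$ trivial gives $c(M_k)\ge k-O(1)$.

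\medskip
\noindent{\bf Case 1: $\beta$ has infinite order.} Choose $\varphi\colon H_1(N;\Z)\to\Z$ with $\varphi(\beta)>0$. Put $n=\varphi(\alpha)+k\varphi(\beta)$, and let $t$ be a point of $\frac1n\Z$ nearest to $1/(2\varphi(\beta))$. Then $u=t\varphi$ satisfies \eqref{eq:goal}.

\medskip
\noindent{\bf Case 2: $\beta$ has even order.} Since $\R/\Z$ is divisible, there is a homomorphism $u_0\colon H_1(N;\Z)\to\R/\Z$ with $u_0(\beta)=\frac12$. The image of $H_1(\partial N;\Z)$ in $H_1(N;\Z)$ has rank one, so there is $\varphi\colon H_1(N;\Z)\to\Z$ with $\varphi(\alpha)\ne0$ and $\varphi(\beta)=0$. For a suitable $t\in\R$, the homomorphism $u=u_0+t\varphi$ satisfies \eqref{eq:goal}.

\medskip
\noindent{\bf Case 3: $\beta$ is null-homologous and $N(\beta)$ is irreducible.} Apply Theorem~\ref{thm:GSZ} to the core of the filling $N(\alpha)$.

Suppose that one of $(0,\frac12)$ and $(\frac12,\frac12)$ lies in $\Lambda(N)$. Intersection modulo two with a Seifert surface defines a flat line bundle with holonomy $-1$ along $\alpha$ and $1$ along $\beta$. Tensoring with it shows that both points lie in $\Lambda(N)$. The first satisfies \eqref{eq:goal} if $k$ is even, and the second if $k$ is odd.

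Otherwise the image of $\Lambda(N)$ contains a closed curve separating the two points. Choose discs about them that miss this curve. Every point of the segment
\[ u(\alpha)=x,\qquad u(\beta)=\frac{\lfloor k/2\rfloor-x}{k},\qquad0\le x\le\tfrac12, \]
satisfies $u(\alpha+k\beta)=0$ and $\|u(\beta)-\frac12\|\le1/k$. For large $k$, the segment starts in the first disc and ends in the second. So it meets the curve, and hence contains a point of $\Lambda(N)$.
\end{proof}

\subsection{Further examples}

If $K$ is hyperbolic, then all but finitely many of the manifolds $S^3_{1/k}(K)$ are hyperbolic integral homology spheres, and their volumes are bounded. If $K$ is the $(a,b)$--torus knot, then Corollary~\ref{cor:spheres} concerns Brieskorn spheres. It gives
\[ c\bigl(\Sigma(a,b,abk\pm1)\bigr)=k+O(1) \]
for fixed coprime $a,b\ge2$ and all $k\ge1$.

Two questions are left open here. The first is whether the term $C_0\,\ell(p/q)$ can be removed from Theorem~\ref{thm:knots}. The second is whether the conclusion of Theorem~\ref{thm:twist} holds for every twist family of fillings of a one-cusped hyperbolic manifold. The cases not covered are those in which $\beta$ has odd order greater than one, or $\beta$ is null-homologous and $N(\beta)$ is reducible.


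\end{document}
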